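\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal classical simulation of\\ interactive quantum communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a new classical simulation of two-way quantum communication. Any protocol
with a binary outcome that exchanges $Q$ qubits, in any number of rounds and without
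prior entanglement, can be simulated with $2^{2Q/3}Q^{O(1)}$ bits. In particular,
this bounds the randomised communication complexity of every partial Boolean function
of quantum complexity $Q$, and improves on the standard bound $O(4^Q)$. The players
cut the protocol after two thirds of the qubits have been sent and replace the
entangled state at the cut, which neither of them knows, by a short sum of random
product vectors. The simulation retains any fixed fraction of the quantum bias in
every XOR game, up to an exponentially small additive error. We prove that the
exponent $2/3$ is optimal for this guarantee, whereas the exponent $1/2$ suffices for
one-way protocols. More generally, with $e$ shared EPR pairs the optimal cost is
$\min\{4^Q,2^{2(Q+e)/3}\}$, up to factors polynomial in $Q$. Our hard games have
small bias, so for bounded-error computation alone the optimal exponent is only
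confined to $[1/2,2/3]$.
\end{abstract}

\noindent\textbf{Keywords:} Classical simulation, communication complexity,
entanglement, random projection, XOR game.

\section{Introduction}
\label{sec:intro}

In two-party communication, Alice holds an input $x$, Bob holds an input $y$, and
they exchange messages in order to answer a question about the pair. Quantum messages
can be exponentially shorter than classical ones \citep{raz}, and the saving is never
more than exponential \citep{kremer}. This leaves the problem of finding the rate: how
many classical bits can $Q$ qubits replace? For a single quantum message the answer is
known. Sampling and search problems can require $\Theta(2^Q)$ bits
\citep{montanaro,anselm}. Questions with a binary answer require only $O(2^{Q/2})$
bits \citep{raz,montanaro,gosset}, and \citet{wang} recently showed that the exponent
$1/2$ is needed even by interactive classical protocols, improving on the exponent
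$1/3$ of \citet{klartag}.

There are two established ways to simulate a protocol with a binary answer. The first
compresses the message. The sender knows her state exactly and describes a few random
projections of it, which gives the bound $O(2^{Q/2})$. In an interactive protocol,
however, the state soon depends on both inputs and is entangled across the two private
memories, so that nobody is in a position to describe it. The second way ignores the
order of the messages, writes the expected outcome as an inner product of two long
vectors, and estimates that inner product. This applies to all protocols and costs
$O(4^Q)$ bits \citep{linial,degorre}; see also \citet{shi}. We are not aware of a
smaller exponent in the literature for general two-way protocols.

In this paper, we show that $2^{2Q/3}Q^{O(1)}$ bits suffice
(Algorithm~\ref{alg:main} and Theorem~\ref{thm:upper}). The players split the protocol
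after $q$ qubits. Using about $2^q$ bits, they generate a few random product vectors
whose sum is an unbiased estimator of the state at that time, with each player holding
one factor of each product. On product vectors, the rest of the protocol can be
evaluated directly with about $4^{Q-q}$ bits, and the two costs balance at $q=2Q/3$.
The estimator is typically very far from the true state. Nevertheless its noise is
spread so evenly that no bounded observable is much affected by it.

The exponent $2/3$ is not an artefact of the method. In Section~\ref{sec:lower} we
construct a game in which the quantum players share $2r+1$ EPR pairs and pass one qubit
back and forth $r$ times, while classical players need about $4^r$ bits to obtain a
constant fraction of the same bias (Theorem~\ref{thm:lower}). Together, the two
results determine the classical cost of two-way quantum communication in XOR games,
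up to polynomial factors, for every amount of prior entanglement
(Theorem~\ref{thm:main}). The upper bound applies equally to bounded-error computation
of partial functions (Corollary~\ref{cor:functions}). The lower bound does not, since
the bias in our games is exponentially small.

XOR games with limited communication were studied by \citet{junge}, who compared
one-way quantum with one-way classical protocols, and by \citet{amr}, who allowed the
classical players to interact. The corresponding question about the largest possible
gap in query complexity was raised by \citet{aaronson} and answered by \citet{bansal},
\citet{sherstov} and \citet{bravyi}. Several of our ingredients are borrowed. We use
the decomposition of quantum protocols of \citet{yao} and \citet{kremer}, random
probing of a matrix in the manner of \citet{hutchinson}, and the idea of
\citet{gosset} of pairing two independent sketches of a state. Our linear solver
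combines the sign sketch of \citet{alon} with stochastic variance reduction
\citep{johnson,balamurugan}. The lower bound adapts the martingale method of
\citet{girish}, in which a protocol is augmented by messages that keep conditional
covariances small. Traces of products of matrices held alternately by the players were
used for a different separation by \citet{arunachalam}.

Section~\ref{sec:setting} describes the model, the main results and the algorithm.
Section~\ref{sec:design} explains the choices made in the algorithm, and
Section~\ref{sec:lower} presents the hard games. Section~\ref{sec:discussion} discusses
what remains open. All proofs are in Appendix~\ref{sec:proofs}.

\section{Communication setting and methodology}
\label{sec:setting}

We use the standard model of \citet{yao}. In a \emph{$(Q,e)$-protocol}, the players
have private registers of arbitrary finite dimension, which start in a fixed product
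state together with $e$ shared EPR pairs. There are at most $Q$ steps, with the order
of the senders fixed in advance. In each step the sender applies a unitary, depending
on her or his input, and hands over one qubit. Finally, the players measure
$\pm1$-valued observables $E_A(x)$ and $E_B(y)$ on their registers. The
\emph{correlation} $K(x,y)\in[-1,1]$ is the expected product of the two outcomes.
Taking $E_A=I$ covers protocols in which Bob alone gives the answer. The correlation
$P(x,y)$ of a classical protocol is defined in the same way. Classical protocols may
use shared randomness, and their cost is the worst-case number of bits sent. Shared
randomness may be allowed in the quantum protocol too, by conditioning on it.

An \emph{XOR game} $G$ consists of a distribution $\pi$ on a finite set of input pairs
and a target $f(x,y)\in\{-1,1\}$. The \emph{bias} of a protocol with correlation $K$ is
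$\E_\pi(fK)$. Write $\beta_{\mathrm{qu}}(G;Q,e)$ for the supremum of the bias over
$(Q,e)$-protocols, and $\beta_{\mathrm{cl}}(G;k)$ for the supremum over classical
protocols of cost $k$. The \emph{simulation cost} $\kappa(Q,e)$ is the least $k$ such
that
\begin{equation}
\label{eq:kappa}
\beta_{\mathrm{cl}}(G;k)\geq\tfrac12\,\beta_{\mathrm{qu}}(G;Q,e)-4^{-Q}
\qquad\text{for every XOR game }G.
\end{equation}

\begin{theorem}
\label{thm:main}
There is a universal constant $C$ such that, for all $Q\geq C$ and $e\geq0$,
\[
\frac{1}{CQ^4}\leq\frac{\kappa(Q,e)}{\min\{4^Q,\,2^{2(Q+e)/3}\}}\leq Q^C .
\]
In particular, $\kappa(Q,0)=2^{2Q/3+O(\log Q)}$.
\end{theorem}

The constants in \eqref{eq:kappa} are chosen for definiteness. The proof gives the same
result, with a different $C$, if $1/2$ is replaced by any constant in $(0,1)$ and
$4^{-Q}$ by $4^{-Q^a}$ for any fixed $a\geq1$. The upper bound follows from a
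guarantee that holds for each pair of inputs.

\begin{theorem}
\label{thm:upper}
Let $K$ be the correlation of a $(Q,e)$-protocol, let
$\varepsilon,\delta\in(0,1/2]$ and put $\Lambda:=Q+\log_2\{1/(\varepsilon\delta)\}$.
There is a classical protocol of cost
$\min\{4^Q,2^{2(Q+e)/3}\}\,\varepsilon^{-2}\Lambda^{O(1)}$ whose correlation satisfies
\[
|P(x,y)-(1-\varepsilon)K(x,y)|\leq\delta\qquad\text{for all }x,y.
\]
\end{theorem}

For a partial Boolean function $f$, let $\mathsf{R}(f)$ and $\mathsf{Q}(f)$ denote its
two-way randomised and quantum communication complexities with error $1/3$, the latter
without prior entanglement. If $fK\geq1/3$ on the domain of $f$, then
Theorem~\ref{thm:upper} with $\varepsilon=\delta=1/10$ gives $fP\geq1/5$ there. A
majority vote over a constant number of runs yields the following.

\begin{corollary}
\label{cor:functions}
Every partial Boolean function satisfies
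$\mathsf{R}(f)\leq2^{2\mathsf{Q}(f)/3}\,(\mathsf{Q}(f)+2)^{O(1)}$.
\end{corollary}

\subsection{The random product vector simulation algorithm}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ and $\|\cdot\|_{\op}$ for the
Frobenius and operator norms, and $\|\cdot\|_p$ for the $L^p$ norm of a random
variable. We identify the vector $u\otimes\bar v$ with the matrix $uv^*$, so that
bipartite states are matrices of Frobenius norm one.

Consider a $(Q,0)$-protocol, and set $q:=\lceil2Q/3\rceil$ and $D:=2^q$. By the
Yao--Kremer decomposition (Lemma~\ref{lem:yao}), the state after $q$ steps is
\begin{equation}
\label{eq:state}
W=AB^*,\qquad\|W\|_F=1,\qquad\|A\|_F^2=\|B\|_F^2=D^{1/2},
\end{equation}
where $A$ and $B$ have $D$ columns, Alice knows $A$ and Bob knows $B$. Moreover,
\begin{equation}
\label{eq:observable}
K=\ip{W}{\mathcal{O}W},\qquad
\mathcal{O}=\sum_{s=1}^{4^{Q-q}}\mathcal{O}^A_s(x)\otimes\mathcal{O}^B_s(y),
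\end{equation}
where $\mathcal{O}$ is Hermitian, and $\mathcal{O}$ and all the factors in the sum have
operator norm at most one. Note that $4^{Q-q}\leq D$.

Alice splits her matrix into \emph{bands}. For $1\leq i\leq i_*$, let $\Pi_i$ project
onto the left singular vectors of $A$ whose squared singular values lie in
$(2^{-i}D^{1/2},2^{-i+1}D^{1/2}]$, and put $A_i:=\Pi_iA$. Bob defines $\Pi_j'$ and $B_j$
likewise. When $A_i$ and $B_j$ are nonzero, we call $W_{ij}:=A_iB_j^*=\Pi_iW\Pi'_j$ a
\emph{block}, and $n:=\min\{\rank A_i,\rank B_j\}\leq D$ its \emph{size}. We describe
everything for the case $n=\rank B_j$, and regard $W_{ij}$ as a map defined on the
$n$-dimensional range of $B_j$. In the other case the players exchange roles, work with
$W_{ij}^*$, and take adjoints at the end.

Section~\ref{sec:vectors} writes each block as $\sum_\ell S_\ell T_\ell^*$, with $O(Q)$
terms. The method is then as in Algorithm~\ref{alg:main}, where $\clip(t)$ is the
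point of $[-1,1]$ nearest to $t$.

\begin{algorithm}[!ht]
\caption{Simulation by random product vectors}
\label{alg:main}
\textbf{Input}: A $(Q,0)$-protocol, inputs $x$ and $y$, number of bands $i_*$, number
of repetitions $m$.

The players compute their bands and announce the ranks.

\For{$t=1,\ldots,2m$}{
\For{each block and each of its terms $(S_\ell,T_\ell)$}{
Draw a fresh standard complex Gaussian vector $g$ in the domain of the block.

Use the solver of Section~\ref{sec:solver}, so that one player learns $S_\ell g$ and
the other learns $T_\ell g$.
}
Let $\Psi_t$ denote the sum of the outer products $(S_\ell g)(T_\ell g)^*$.
}
Compute $\hat K:=m^{-1}\sum_{t=1}^m\re\ip{\Psi_{2t-1}}{\mathcal{O}\Psi_{2t}}$ from
\eqref{eq:observable}, one pair of outer products at a time.

\textbf{Output}: Alice outputs $1$. Bob outputs a random sign with mean
$\clip\{(1-\varepsilon)\hat K\}$.
\end{algorithm}

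\section{Design considerations}
\label{sec:design}

\subsection{Choice of the random product vectors}
\label{sec:vectors}

Suppose that $\Psi$ and $\Psi'$ are independent copies of a random vector with second
moment operator $\Gamma=\E(\Psi\Psi^*)$. Since $\|\mathcal{O}\|_{\op}\leq1$,
\begin{equation}
\label{eq:variance}
\E|\ip{\Psi'}{\mathcal{O}\Psi}|^2=\tr(\mathcal{O}\Gamma\mathcal{O}\Gamma)
\leq\|\Gamma\|_F^2 .
\end{equation}
Thus only the Frobenius norm of the covariance needs to be small. Its trace, which is
the mean squared error of $\Psi$, may be exponentially large.

The simplest unbiased estimator of a block $M=W_{ij}$ is $(Mg)g^*$. Its covariance has
Frobenius norm $n^{1/2}\|MM^*\|_F$. This is at most one when the $n$ singular values of
$M$ are equal, but it can be as large as $n^{1/2}$. Neither player knows the singular
vectors of $M$, so we separate the scales by means of the resolvents
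$R_\mu:=(\mu^2I+M^*M)^{-1}$. Let $L:=\lceil\log_2n^{1/2}\rceil$ and
$\mu_\ell:=2^\ell n^{-1/2}$, so that $1\leq\mu_L<2$, and define
\begin{equation}
\label{eq:ST}
(S_\ell,T_\ell):=
\begin{cases}
(\mu_0^2MR_{\mu_0},\ I)&\text{if }\ell=0,\\
(3\mu_{\ell-1}^2MR_{\mu_{\ell-1}},\ I-\mu_\ell^2R_{\mu_\ell})&\text{if }1\leq\ell\leq L,\\
(M,\ I-\mu_L^2R_{\mu_L})&\text{if }\ell=L+1.
\end{cases}
\end{equation}

\begin{lemma}
\label{lem:scales}
We have $M=\sum_{\ell=0}^{L+1}S_\ell T_\ell^*$. For each $\ell$, the random matrix
$(S_\ell g)(T_\ell g)^*$ has mean $S_\ell T_\ell^*$, and its covariance operator has
Frobenius norm at most $5$.
\end{lemma}

\subsection{Choice of the linear solver}
\label{sec:solver}

Call $z=(z_A,z_B)$ a \emph{split vector} if Alice holds $z_A$ and Bob holds $z_B$. The
operator $Hz:=(Mz_B,-M^*z_A)$ is skew-Hermitian, and
\begin{equation}
\label{eq:resolvent}
(\mu I+H)^{-1}(0,g)=(-MR_\mu g,\ \mu R_\mu g).
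\end{equation}
So the players need to solve linear systems in $\mu I+H$. One accurate multiplication
by $H$ costs about $D$ bits, and the condition number can be of order $n^{1/2}$, so an
ordinary iterative method is too expensive. We instead take many small steps, in each
of which the players exchange just one random projection of their vectors. The bands
ensure that the noise in a step has variance $O(D/n)$, which exactly offsets the
smallest value $\mu^2=1/n$ that occurs.

\begin{lemma}
\label{lem:solver}
Consider a block of size $n$, and let $n^{-1/2}\leq\mu\leq2$ and $\theta\in(0,1/2]$.
Given a split vector $w$ with $|w|\leq1/\theta$, the players can use
$O(D\log^2(D/\theta))$ bits to compute a split vector that is within distance $\theta$
of $(\mu I+H)^{-1}w$ with probability at least $1-\theta$.
\end{lemma}

\subsection{Comparison with one-way protocols}
\label{sec:oneway}

If Alice sends all the qubits and $e=0$, then the guarantee of Theorem~\ref{thm:upper}
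costs only $2^{Q/2}\varepsilon^{-2}\Lambda^{O(1)}$ bits, by essentially the method of
\citet{gosset}. Alice first samples the result of measuring her remaining register in
an eigenbasis of $E_A$. This fixes her output and leaves a pure message
$\psi\in\mathbb{C}^{2^Q}$ that she knows. She sends $\ip{g_i}{\psi}$ for
$k=\lceil2^{Q/2}\rceil$ shared standard complex Gaussian vectors. Then
$k^{-1}\sum_i\ip{g_i}{\psi}g_i$ has mean $\psi$ and covariance $I/k$, of Frobenius norm
at most one, so \eqref{eq:variance} and Lemma~\ref{lem:clip} apply. The larger exponent
in Theorem~\ref{thm:main} is therefore caused by interaction, and not by the small
additive error in \eqref{eq:kappa}.

\section{A matching lower bound}
\label{sec:lower}

Fix $r\geq1$ and let $N:=4^r$. Alice receives $x=(U_0,U_1,\ldots,U_r)$ and Bob receives
$y=(V_0,V_1,\ldots,V_r)$, where $U_0,V_0\in\mathrm{SO}(N)$ and the other matrices lie in
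$\mathrm{SO}(2N)$. Each player has an $N$-dimensional memory, and there is one
travelling qubit. The matrices $U_0$ and $V_0$ act on the respective memories. For
$t\geq1$, the matrix $U_t$ acts on the qubit and Alice's memory, and $V_t$ acts on the
qubit and Bob's memory. With
$\Omega:=|0\rangle\otimes N^{-1/2}\sum_{i=1}^N|i\rangle|i\rangle$, define
\begin{equation}
\label{eq:hard}
K_r(x,y):=\ip{\Omega}{V_rU_r\cdots V_1U_1V_0U_0\,\Omega}.
\end{equation}

This is the correlation of an $(r,2r+1)$-protocol, obtained by folding the circuit in
half and applying a Hadamard test. The memories use $2r$ EPR pairs, and the last pair
gives each player a copy of a control bit. The qubit starts with Alice and changes
hands $r$ times, which makes $r+1$ turns. If the control is $0$, the players apply
$U_0$ and $V_0$, and then the first $r$ of the gates $U_1,V_1,\ldots,U_r,V_r$ in turns
$1,\ldots,r$. If it is $1$, they apply the first $r$ of the gates
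$V_r^T,U_r^T,\ldots,V_1^T,U_1^T$ in turns $2,\ldots,r+1$. The final state is
$2^{-1/2}(|00\rangle\psi_0+|11\rangle\psi_1)$ with $\ip{\psi_1}{\psi_0}=K_r$, and
measuring the Pauli $X$ observable on both controls gives correlation $K_r$.

The game asks for the sign of $K_r$, on Haar distributed inputs reweighted by $|K_r|$.
We discretise the inputs in the proof to make it finite.

\begin{theorem}
\label{thm:lower}
There is a universal constant $C$ with the following property. For each $r\geq1$ there
is an XOR game $G_r$ in which an $(r,2r+1)$-protocol has bias $\beta_r\geq4^{-r}/2$,
while
\[
\beta_{\mathrm{cl}}(G_r;k)\leq Cr^2\Bigl(\frac{k}{4^r}\Bigr)^{1/2}\beta_r
\qquad\text{for }1\leq k\leq\frac{4^r}{72r^4}.
\]
\end{theorem}

To see where the bound comes from, write $U_t^{ij}$ and $V_t^{ij}$, with
$i,j\in\{0,1\}$, for the $N\times N$ blocks of the gates. Summing over the successive
values $c=(c_1,\ldots,c_{2r-1})$ of the travelling qubit, with $c_0=c_{2r}=0$, gives
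\begin{equation}
\label{eq:features}
K_r=\frac1N\sum_c\tr(a_cb_c^T)=\frac{\ip{a}{b}}{N},\qquad
\begin{aligned}
a_c&:=U_r^{c_{2r-1}c_{2r-2}}\cdots U_1^{c_1c_0}U_0,\\
b_c&:=V_r^{c_{2r}c_{2r-1}}\cdots V_1^{c_2c_1}V_0.
\end{aligned}
\end{equation}
The vectors $a=a(x)$ and $b=b(y)$ have $N^3/2$ coordinates, but depend on only
$O(rN^2)$ parameters. Even so, their linear functionals obey Gaussian moment bounds up
to order $N/r^2$ (Lemma~\ref{lem:moments}). This is enough to show that a protocol with
$k\ll N$ bits correlates with $\ip{a}{b}$ hardly better than one that reads $k$
coordinates (Lemma~\ref{lem:martingale}).

\section{Discussion and extensions}
\label{sec:discussion}

We have determined, up to polynomial factors, how much classical communication is needed
to match the bias of an interactive quantum protocol. Theorem~\ref{thm:main} also
measures the worth of entanglement for this purpose. Each of the first $2Q$ EPR pairs
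raises the exponent by as much as a transmitted qubit does, and further pairs do not
raise it at all.

The main remaining question concerns constant bias. By Corollary~\ref{cor:functions}
and \citet{wang}, the least $\gamma$ for which
$\mathsf{R}(f)\leq2^{(\gamma+o(1))\mathsf{Q}(f)}$ holds for all partial functions lies
in $[1/2,2/3]$. We conjecture that $\gamma=2/3$, and that this is witnessed by deciding
the sign of $K_r$ under the promise $|K_r|\geq1/3$. We have not proved this. Our
argument controls a linear reweighting of independent inputs, and such a reweighting
puts very little mass on the promise.

A second question concerns rounds. The protocol of Section~\ref{sec:lower} uses
$\Theta(Q)$ messages, and we do not know the optimal exponent for a fixed number of
them. Finally, Algorithm~\ref{alg:main} is itself highly interactive, and it would be
interesting to know the best exponent attainable with a single classical message.

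\appendix

\section{Technical results and proofs}
\label{sec:proofs}

We use two standard probabilistic facts. First, if $Z$ is a polynomial of degree at
most $d$ in jointly Gaussian variables, then
\begin{equation}
\label{eq:hyper}
\|Z\|_p\leq(p-1)^{d/2}\|Z\|_2\qquad(p\geq2);
\end{equation}
see \citet[Theorem~5.10]{janson}. Second, there is a universal constant $C_0$ such that,
if $U$ is Haar distributed on $\mathrm{SO}(n)$ with $n\geq4$ and $F$ is $1$-Lipschitz
for the Frobenius norm, then
\begin{equation}
\label{eq:haar}
\|F(U)-\E F(U)\|_p\leq C_0(p/n)^{1/2}\qquad(p\geq2).
\end{equation}
This is the moment form of the sub-Gaussian tail bound in
\citet[Theorem~5.17]{meckes}.

\subsection{Proof of Theorem~\ref{thm:upper}}

We begin with the decomposition of \citet{yao} and \citet{kremer}, keeping track of the
norms.

\begin{lemma}
\label{lem:yao}
Any $q$ consecutive steps, of which Alice sends $q_A$ and Bob sends $q_B$, implement a
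unitary $\sum_{c\in\{0,1\}^q}X_c(x)\otimes Y_c(y)$, where the $X_c$ and $Y_c$ are
contractions and
\[
\sum_cX_c^*X_c=2^{q_B}I,\quad\sum_cX_cX_c^*=2^{q_A}I,\quad
\sum_cY_c^*Y_c=2^{q_A}I,\quad\sum_cY_cY_c^*=2^{q_B}I.
\]
\end{lemma}

\begin{proof}
For one step in which Alice applies $U$ and sends a qubit, take
$X_c=(I\otimes\langle c|)U$ and $Y_c=I\otimes|c\rangle$. A step of Bob's is symmetric,
and the constants in the four identities multiply under composition.
\end{proof}

Apply the lemma to the first $q$ steps and the initial state $u_0\otimes v_0$. The
matrices $A$ and $B$ with columns $X_cu_0$ and $\overline{Y_cv_0}$ have squared
Frobenius norms $2^{q_B}$ and $2^{q_A}$, and rescaling them by reciprocal constants
gives \eqref{eq:state}. Applying the lemma to the remaining steps gives
\eqref{eq:observable}, with
$\mathcal{O}=\sum_{c,c'}X_c^*E_AX_{c'}\otimes Y_c^*E_BY_{c'}$.

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
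The identity
\[
\frac{4\mu^2}{4\mu^2+\sigma^2}-\frac{\mu^2}{\mu^2+\sigma^2}
=\frac{3\mu^2}{\mu^2+\sigma^2}\cdot\frac{\sigma^2}{4\mu^2+\sigma^2}
\]
shows that
$S_\ell T_\ell^*=M(\mu_\ell^2R_{\mu_\ell}-\mu_{\ell-1}^2R_{\mu_{\ell-1}})$ for
$1\leq\ell\leq L$, so the sum telescopes to $M$.

For any matrices $S$, $T$ and $Y$ of suitable sizes, the variable
$\ip{Y}{(Sg)(Tg)^*}=g^*T^*Y^*Sg$ has mean $\ip{Y}{ST^*}$ and variance
$\|T^*Y^*S\|_F^2$. Hence $(Sg)(Tg)^*$ has mean $ST^*$ and covariance operator
$Y\mapsto SS^*YTT^*$, whose Frobenius norm is $\|SS^*\|_F\|TT^*\|_F$.

Let $\sigma_1,\ldots,\sigma_n$ be the singular values of $M$, so that
$\sum_i\sigma_i^2\leq1$. Both $\mu\sigma/(\mu^2+\sigma^2)$ and
$\sigma^2/(\mu^2+\sigma^2)$ are at most $\min(1,\sigma/\mu)$, and
$\sum_i\min(1,\sigma_i/\mu)^4\leq\mu^{-2}$. For $1\leq\ell\leq L$, it follows that
$\|S_\ell S_\ell^*\|_F\leq9\mu_{\ell-1}$ and $\|T_\ell T_\ell^*\|_F\leq1/\mu_\ell$, with
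product at most $9/2$. For $\ell=L+1$ both norms are at most one. For $\ell=0$, the
singular values of $S_0$ are at most $\mu_0/2$, so the product is at most
$n\mu_0^2/4=1/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solver}]
The nonzero squared singular values of a band differ by at most a factor of two, so
$\|A_i\|_{\op}^2$ and $\|B_j\|_{\op}^2$ are at most $2D^{1/2}/n$. With $\nu:=2D/n\geq2$,
we therefore have
\begin{equation}
\label{eq:nu}
\|A_i\|_F^2\|B_j\|_{\op}^2\leq\nu,\qquad\|B_j\|_F^2\|A_i\|_{\op}^2\leq\nu,\qquad
\nu/\mu^2\leq2D.
\end{equation}
Also $\|H\|_{\op}\leq1$ and $\re\ip{z}{Hz}=0$ for all $z$, whence
$\|(\mu I+H)^{-1}\|_{\op}\leq1/\mu\leq D^{1/2}$. Each transmitted number is rounded at
random, without bias, to a neighbouring point of the grid
$h(\mathbb{Z}+\mathrm{i}\mathbb{Z})$, where $h$ is chosen below.

\emph{Two ways to estimate $Hz$.} For an \emph{accurate product}, Bob sends the $D$
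entries of $B_j^*z_B$ and Alice multiplies by $A_i$. The other component is treated
symmetrically. The error is always $O(Dh)$. For a \emph{cheap product}, the players
draw a fresh shared uniform $s\in\{-1,1\}^D$, Bob sends the single number
$s^TB_j^*z_B$, and Alice multiplies it by $A_is$. Again the other component is
symmetric. The result $\widetilde{Hz}$ is unbiased. Since $\E|s^Tv|^4\leq3|v|^4$ for
$v\in\mathbb{C}^D$, the Cauchy--Schwarz inequality, applied to each row of $A_i$, gives
$\E(|s^Tv|^2|A_is|^2)\leq3|v|^2\|A_i\|_F^2$. By \eqref{eq:nu},
\begin{equation}
\label{eq:cheap}
\E|\widetilde{Hz}-Hz|^2\leq3\nu|z|^2+2Dh^2 .
\end{equation}

\emph{One epoch.} Let $z_*:=(\mu I+H)^{-1}w$, and let $z$ be the current approximation.
With one accurate product, the players compute a split vector $\rho$ within $O(Dh)$ of
$w-(\mu I+H)z$. Then $d_*:=(\mu I+H)^{-1}\rho$ satisfies $|z+d_*-z_*|=O(D^{3/2}h)$. Put
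$\eta:=\mu/(100\nu)$ and $d_0:=0$, and iterate
\[
d_{t+1}:=d_t-\eta\bigl(\mu d_t+\widetilde{Hd_t}-\rho\bigr).
\]
Write $\Delta_t:=d_t-d_*$. Conditionally on the past, $\Delta_{t+1}$ has mean
$(1-\eta\mu)\Delta_t-\eta H\Delta_t$. By \eqref{eq:cheap} and
$|d_t|^2\leq2|\Delta_t|^2+2|d_*|^2$, its conditional second moment is at most
\begin{align*}
&\{(1-\eta\mu)^2+\eta^2+6\nu\eta^2\}|\Delta_t|^2+\eta^2(6\nu|d_*|^2+2Dh^2)\\
&\qquad\leq(1-\eta\mu)|\Delta_t|^2+\eta^2(6\nu|d_*|^2+2Dh^2),
\end{align*}
where we used $\eta^2(\mu^2+1+6\nu)\leq11\nu\eta^2\leq\eta\mu$. After
$t_*:=\lceil4/(\eta\mu)\rceil=O(D)$ steps, conditionally on $z$ and $\rho$,
\[
\E|\Delta_{t_*}|^2\leq\{\exp(-4)+0.06\}|d_*|^2+Dh^2\leq|d_*|^2/9+Dh^2 .
\]
The players now replace $z$ by $z+d_{t_*}$. If the root mean squared distance to $z_*$
was $\xi$ before the epoch, it is at most $\xi/3+O(D^{3/2}h)$ afterwards.

\emph{Total cost.} Start from $z=0$, for which $\xi\leq D^{1/2}/\theta$, and take $h$ to
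be a small constant multiple of $\theta^2D^{-3/2}$. After $O(\log(D/\theta))$ epochs we
have $\xi\leq\theta^2$, so the error exceeds $\theta$ with probability at most
$\theta^2\leq\theta/2$. In all, $O(D\log(D/\theta))$ numbers are sent, and by the
bounds above each has second moment $(D/\theta)^{O(1)}$. By Markov's inequality and a
union bound, with probability at least $1-\theta/2$ they all fit in $O(\log(D/\theta))$
bits. If one does not, the players stop and return zero.
\end{proof}

The next lemma turns an unbiased estimator into a random sign.

\begin{lemma}
\label{lem:clip}
Let $\varepsilon,\delta\in(0,1/2]$ and $p:=\lceil\log_2(3/\delta)\rceil$. Let $\hat K$
be a real polynomial of degree at most four in Gaussian variables, with mean
$K'\in[-1,1]$ and standard deviation at most $\varepsilon/(2p^2)$. Then
$|\E\clip\{(1-\varepsilon)\hat K\}-(1-\varepsilon)K'|\leq\delta/3$.
\end{lemma}

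\begin{proof}
By \eqref{eq:hyper}, $Z:=\hat K-K'$ satisfies $\|Z\|_p\leq\varepsilon/2$. Clipping has
no effect when $|Z|\leq\varepsilon$, and otherwise changes the value by at most $|Z|$.
The mean therefore changes by at most
$\varepsilon^{1-p}\E|Z|^p\leq2^{-p}\leq\delta/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
First let $e=0$, and consider Algorithm~\ref{alg:main} in exact arithmetic. The sum of
the blocks is $W':=(\sum_i\Pi_i)W(\sum_j\Pi_j')$, so $\|W'\|_F\leq1$. The parts of $A$
and $B$ outside the bands have squared operator norm at most $2^{-i_*}D^{1/2}$, and
hence $\|W-W'\|_F\leq2(2^{-i_*}D)^{1/2}$. For a suitable $i_*=O(\Lambda)$, the number
$K':=\ip{W'}{\mathcal{O}W'}\in[-1,1]$ is thus within $\delta/3$ of $K$.

Each $\Psi_t$ is a sum of at most $m_0=O(\Lambda^3)$ independent outer products. By
Lemma~\ref{lem:scales}, it has mean $W'$, and its second moment operator has Frobenius
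norm at most $1+5m_0$. By \eqref{eq:variance}, $\hat K$ has mean $K'$ and variance at
most $(1+5m_0)^2/m$. It is a polynomial of degree four in the Gaussian vectors, so
Lemma~\ref{lem:clip} applies for some $m=\varepsilon^{-2}\Lambda^{O(1)}$. In exact
arithmetic, the mean output is therefore within $2\delta/3$ of $(1-\varepsilon)K$.

It remains to compute $\hat K$ to within $\delta/6$ with probability at least
$1-\delta/12$, since this changes the mean output by at most $\delta/3$. With
probability at least $1-\delta/24$, all the Gaussian vectors have norm $2^{O(\Lambda)}$.
The same then holds for the vectors $S_\ell g$ and $T_\ell g$, as the operators in
\eqref{eq:ST} have norm at most $3$. Now $m\hat K$ is the real part of a sum of at most
$mm_0^2$ terms of the form
\[
\ip{u'\otimes\bar v'}{\mathcal{O}(u\otimes\bar v)}
=\sum_{s=1}^{4^{Q-q}}\ip{u'}{\mathcal{O}_s^Au}\,\ip{\bar v'}{\mathcal{O}_s^B\bar v}.
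\]
So it suffices for Alice to know $u,u'$ and Bob to know $v,v'$ to within
$\theta:=2^{-C'\Lambda}$, for a large constant $C'$, and for Alice to send the at most
$D$ numbers $\ip{u'}{\mathcal{O}_s^Au}$ to the same accuracy. By \eqref{eq:resolvent},
each of the required vectors is obtained from at most one call to
Lemma~\ref{lem:solver} with parameter $\theta/12$, or from one accurate product. If
$C'$ is large enough, all the calls succeed with probability at least $1-\delta/24$.
The total cost is
\[
O(mm_0D\Lambda^2+mm_0^2D\Lambda)=2^{2Q/3}\varepsilon^{-2}\Lambda^{O(1)}.
\]

If $0<e\leq2Q$, Alice can create the EPR pairs and send one half of each, and we apply
the above to the resulting $(Q+e,0)$-protocol.

If $e>2Q$, the minimum in the theorem is $4^Q$, and we use the known inner product
method \citep{linial,degorre}. Let $\omega$ be the initial state and apply
Lemma~\ref{lem:yao} to the whole protocol. Then $K=\ip{u}{v}$, where
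\[
u:=\bigl((X_{c'}^*E_AX_c\otimes I)\omega\bigr)_{c,c'},\qquad
v:=\bigl((I\otimes Y_c^*E_BY_{c'})\omega\bigr)_{c,c'},\qquad|u|^2=|v|^2=2^Q.
\]
Regard $u$ and $v$ as real vectors. For a shared standard real Gaussian vector $g$, the
product $\ip{g}{u}\ip{g}{v}$ has mean $K$ and variance at most $2\cdot4^Q$. The players
average $4^Q\varepsilon^{-2}\Lambda^{O(1)}$ independent copies, sending $O(\Lambda)$
bits for each, and Lemma~\ref{lem:clip} applies as before.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:main}}

\begin{lemma}
\label{lem:moments}
Let all the $U_t$ and $V_t$ be independent and Haar distributed, and put
$\sigma^2:=2^{-r}/N$. The vector $a$ in \eqref{eq:features} has mean zero, covariance
$\sigma^2I$ and norm at most $8^r\sigma$. For a universal constant $C_1\geq1$ and every
unit vector $\phi$,
\[
\|\ip{a}{\phi}\|_p\leq C_1\sigma p^{1/2}\qquad(2\leq p\leq N/r^2).
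\]
The same statements hold for $b$.
\end{lemma}

\begin{proof}
Consider the vector $\tilde a$ of all $4^r$ matrices
$U_r^{i_rj_r}\cdots U_1^{i_1j_1}U_0$. The vector $a$ consists of those with $j_1=0$, and
$b$ has the distribution of those with $i_r=0$. It therefore suffices to treat
$\tilde a$. Since $\sum_{i,j}(U_t^{ij})^TU_t^{ij}=2I$, we have
$|\tilde a|^2=2^rN=(8^r\sigma)^2$.

Regard $\phi^{(r)}:=\phi$ as a family of $N\times N$ matrices indexed by
$\{0,1\}^{2r}$. For $t=r,\ldots,1$, define
\[
\phi^{(t-1)}_w:=\sum_{i,j\in\{0,1\}}(U_t^{ij})^T\phi^{(t)}_{ijw},
\qquad w\in\{0,1\}^{2(t-1)}.
\]
Then $\ip{\tilde a}{\phi}=\tr(U_0^T\phi^{(0)})$, and $\phi^{(t)}$ depends only on
$U_{t+1},\ldots,U_r$. For $n\geq3$, the entries of a Haar matrix in $\mathrm{SO}(n)$ are
centred and uncorrelated, with variance $1/n$. Hence
$\E(|\phi^{(t-1)}|^2\mid\phi^{(t)})=|\phi^{(t)}|^2/2$, and $\ip{\tilde a}{\phi}$ has
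mean zero and variance $2^{-r}/N$.

Given $\phi^{(t)}$, the Cauchy--Schwarz inequality shows that $|\phi^{(t-1)}|$ is a
$|\phi^{(t)}|$-Lipschitz function of $U_t$. By \eqref{eq:haar}, for $p\leq N/r^2$ its
conditional $L^p$ norm is at most $(2^{-1/2}+C_0/r)|\phi^{(t)}|$. Iterating gives
$\|\,|\phi^{(0)}|\,\|_p\leq2^{-r/2}\exp(2^{1/2}C_0)$. One more application of
\eqref{eq:haar}, to the centred linear function $U_0\mapsto\tr(U_0^T\phi^{(0)})$,
completes the proof.
\end{proof}

The following lemma is a version of the level-one bound of \citet{girish} that needs
only one finite moment. The device of adding messages to control the conditional
covariances is theirs.

\begin{lemma}
\label{lem:martingale}
Let $k\geq2$ and $h\geq1$ be integers, and put $J:=\lceil\log_2k\rceil$ and $p:=4kJh$.
Let $x$ and $y$ be independent. Suppose that $a=a(x)$ and $b=b(y)$ are real random
vectors of the same dimension, with mean zero, covariance at most $I$ and norm at most
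$2^h$, and that $\|\ip{a}{\phi}\|_p$ and $\|\ip{b}{\phi}\|_p$ are at most $p^{1/2}$ for
every unit vector $\phi$. If $F\in[-1,1]$ is determined by the transcript of a
deterministic protocol of cost $k$, then
\[
|\E(F\ip{a}{b})|\leq24p/k^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\lambda:=48p/k>1$. We refine the protocol as follows. Suppose that, after a message
from Alice, the covariance of $a$ given the transcript has largest eigenvalue
$s^2>\lambda$, with unit eigenvector $\phi$. Alice then sends the \emph{extra message}
$\lfloor\ip{a}{\phi}/s\rfloor$, which fits in $3h$ bits. She repeats this until the
covariance is at most $\lambda I$, and then the original protocol resumes. Bob does the
same with $b$. Once $kJ$ extra messages have been sent in total, no more are sent and
the original protocol runs to its end. The refined protocol has cost at most
$k+3hkJ\leq p$.

Index time by messages, adding empty ones at the end so that the final time $T$ is
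deterministic. Let $a_t,b_t$ and $\Sigma^a_t,\Sigma^b_t$ be the conditional means and
covariances at time $t$. The inputs are independent given any transcript, and a message
changes the conditional distribution of the sender's input only. In particular,
$\E(F\ip{a}{b})=\E(F\ip{a_T}{b_T})$.

\emph{Step 1: the size of the means.} There are at most $2^p$ complete transcripts. For
each one, let $\phi$ be a unit vector in the direction of the corresponding value of
$a_T$. By Jensen's inequality, that transcript contributes at most
$\E|\ip{a}{\phi}|^p\leq p^{p/2}$ to $\E|a_T|^p$. The same holds for $b_T$, so
\begin{equation}
\label{eq:energy}
Z:=|a_T|^2+|b_T|^2\quad\text{satisfies}\quad\|Z\|_{p/2}\leq8p.
\end{equation}

\emph{Step 2: the extra messages rarely run out.} An extra message from Alice confines
$\ip{a}{\phi}$ to an interval of length $s$, and so reduces its conditional variance
from $s^2$ to at most $s^2/4$. Hence the submartingale $|a_t|^2+|b_t|^2$ has conditional
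expected increment at least $3\lambda/4$ at each extra message. Let $\mathcal{E}_j$ be
the event that at least $jk$ extra messages are sent, and let $\tau_j$ be the time of
the $jk$th one, with $\tau_0=0$ and with $\tau_j=T$ outside $\mathcal{E}_j$. Summing the
conditional increments after $\tau_j$ on the event $\mathcal{E}_j$, and then using
H\"older's inequality and \eqref{eq:energy}, we find for $0\leq j<J$ that
\[
36p\,\PP(\mathcal{E}_{j+1})=\tfrac34\lambda k\,\PP(\mathcal{E}_{j+1})
\leq\E(Z\mathbf{1}_{\mathcal{E}_j})\leq8p\,\PP(\mathcal{E}_j)^{1-2/p}.
\]
If $\PP(\mathcal{E}_J)>2^{-J}$, then $\PP(\mathcal{E}_j)^{-2/p}\leq2^{2J/p}\leq2$ for
all $j\leq J$. This gives $\PP(\mathcal{E}_{j+1})\leq\PP(\mathcal{E}_j)/2$ for all
$j<J$, a contradiction. Thus $\PP(\mathcal{E}_J)\leq2^{-J}\leq1/k$.

\emph{Step 3: a supermartingale.} Up to time $\tau:=\tau_J$, the receiver of each
message has conditional covariance at most $\lambda I$. Indeed, both players satisfy
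this bound initially, and a player who violates it keeps sending until it is restored.
Consider
\[
\Xi_t:=\ip{a_t}{b_t}^2+b_t^T\Sigma^a_tb_t+a_t^T\Sigma_t^ba_t
-\lambda(|a_t|^2+|b_t|^2).
\]
Suppose that $t<\tau$ and that Alice sends the next message. Write $\E_t$ for
conditional expectation at time $t$ and $\Delta:=a_{t+1}-a_t$. Then $\E_t\Delta=0$ and
$\E_t\Sigma^a_{t+1}=\Sigma^a_t-\E_t(\Delta\Delta^T)$, while $b_t$ and $\Sigma_t^b$ do
not change. The expected changes in the first two terms of $\Xi_t$ are
$\E_t\ip{\Delta}{b_t}^2$ and its negative. Therefore
\[
\E_t\Xi_{t+1}-\Xi_t=\E_t\{\Delta^T(\Sigma^b_t-\lambda I)\Delta\}\leq0,
\]
and the same holds for Bob's messages. Since $\Xi_0=0$, optional stopping yields
$\E\ip{a_\tau}{b_\tau}^2\leq\lambda\E Z\leq384p^2/k$.

Finally, $\tau=T$ outside $\mathcal{E}_J$, and $|\ip{a_T}{b_T}|\leq Z/2$. As $p/2\geq2$,
\[
\E|\ip{a_T}{b_T}|\leq\E|\ip{a_\tau}{b_\tau}|+\tfrac12\|Z\|_2\,\PP(\mathcal{E}_J)^{1/2}
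\leq\frac{(384^{1/2}+4)p}{k^{1/2}}\leq\frac{24p}{k^{1/2}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $x$ and $y$ be independent and Haar distributed. The vectors $a$ and $b$ have
dimension $2^{2r-1}N^2$, so by \eqref{eq:features} and Lemma~\ref{lem:moments},
\begin{equation}
\label{eq:secondmoment}
\E K_r^2=\frac{2^{2r-1}N^2\sigma^4}{N^2}=\frac1{2N^2}.
\end{equation}
Consider a deterministic protocol of cost $k$, where $1\leq k\leq N/(72r^4)$, and let
$F$ be the product of its outputs. If the players announce their outputs, then $F$ is
determined by a transcript of at most $k':=k+2\leq3k$ bits. Apply
Lemma~\ref{lem:martingale} with cost $k'$ and $h=3r$ to the vectors $a/(C_1\sigma)$ and
$b/(C_1\sigma)$. Here $J\leq2r$ and $p\leq24k'r^2\leq N/r^2$, so the hypotheses hold by
Lemma~\ref{lem:moments}. For a universal constant $C_2$, we obtain
\begin{equation}
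\label{eq:classical}
|\E(FK_r)|\leq\frac{C_1^2\sigma^2}{N}\cdot\frac{24p}{(k')^{1/2}}
\leq\frac{C_2r^2k^{1/2}}{2^rN^2}.
\end{equation}

We now define the game. Since $K_r$ is uniformly continuous, there are measurable maps
$x\mapsto\hat x$ and $y\mapsto\hat y$ with finite ranges such that
$\tilde K:=K_r(\hat x,\hat y)$ is always within $2^{-r}/(8N^2)$ of $K_r(x,y)$. As
$|K_r|\leq1$, \eqref{eq:secondmoment} gives $\E\tilde K^2\geq1/(4N^2)$. Let $G_r$ have
target $\operatorname{sign}(\tilde K)$, and let its input distribution be the law of
$(\hat x,\hat y)$ reweighted by $|\tilde K|/\E|\tilde K|$. The protocol of
Section~\ref{sec:lower} has bias
\[
\beta_r:=\frac{\E\tilde K^2}{\E|\tilde K|}\geq(\E\tilde K^2)^{1/2}\geq\frac1{2N}.
\]
A deterministic protocol for $G_r$ is also a protocol on the inputs $(x,y)$. By
\eqref{eq:classical}, its bias is
\[
\frac{\E(F\tilde K)}{\E|\tilde K|}=\frac{\E(F\tilde K)}{\E\tilde K^2}\,\beta_r
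\leq4(C_2+1)\,r^2k^{1/2}2^{-r}\beta_r .
\]
Averaging over the shared randomness extends this to all classical protocols.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, take $\varepsilon=1/2$ and $\delta=4^{-Q}$ in
Theorem~\ref{thm:upper}, multiply by $f$ and average over $\pi$.

For the lower bound, let $r:=\min\{Q-2,\lfloor(Q+e-1)/3\rfloor\}$. Then
$r+\max(0,2r+1-e)\leq Q$. A $(Q,e)$-protocol can therefore distribute any missing EPR
pairs and run the protocol of Section~\ref{sec:lower}, so that
$\beta_{\mathrm{qu}}(G_r;Q,e)\geq\beta_r$. Also $4^{-Q}\leq4^{-r}/16\leq\beta_r/8$, and
hence the right-hand side of \eqref{eq:kappa} is at least $3\beta_r/8$ for $G=G_r$. Put
$k:=\lfloor c\,4^r/r^4\rfloor$ for a small universal constant $c>0$. Since
$r\geq Q/3-1$, we have $k\geq1$ for large $Q$, and Theorem~\ref{thm:lower} gives
$\beta_{\mathrm{cl}}(G_r;k)\leq\beta_r/4$. Thus $\kappa(Q,e)\geq k+1>c\,4^r/r^4$. The
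result follows because $r\leq Q$ and $4^r\geq\min\{4^Q,2^{2(Q+e)/3}\}/16$.
\end{proof}

\end{document}
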